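\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\br}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mbr}{m^{\operatorname{BR}}}
\newcommand{\mbms}{m^{\operatorname{BMS}}}
\newcommand{\mt}{m^{\triangle}}
\newcommand{\e}{\epsilon}
\newcommand{\ue}{\mathbf e}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathsf A}

\begin{document}

\title[Mixing of unipotent flows]{Mixing and multiple mixing of unipotent flows for the Burger-Roblin measure}
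\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a Zariski dense geometrically finite subgroup of $G=\SO(d+1,1)^\circ$, with critical exponent $\delta$ and maximal cusp rank $\kappa$. We prove that a unipotent flow on $\G\ba G$ is mixing for the Burger-Roblin measure, in the sense of Krickeberg, if and only if $\delta\ge 2\kappa/3$, and we find the rate of decay of correlations for every $\delta$.

We also prove mixing of any given order, with a power saving error term, when $\delta$ is close enough to $d$, and show that mixing of all orders fails for every convex cocompact group of infinite covolume. The main ingredient for higher orders is a bound on multiple correlations whose exponent does not depend on the spectral gap of $\G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge1$ and let $G=\SO(d+1,1)^\circ$ act on the hyperbolic space $\bH^{d+1}$. Throughout, $\G<G$ is a torsion-free Zariski dense discrete subgroup, with limit set $\Lambda$ and critical exponent $\delta$. We put
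$$X:=\G\ba G\quad\text{and}\quad \theta:=d-\delta .$$
Let $A=\{a_s\}$ be the subgroup giving the frame flow on $X$, let $M$ be the compact part of its centralizer, and let $N=\{n_u:u\in\br^d\}$ be its expanding horospherical subgroup. Every unipotent one-parameter subgroup of $G$ is conjugate into $N$. For $d=1$ the action of $N$ is the horocycle flow.

If $\G$ is a lattice, unipotent flows are mixing of all orders for the Haar measure, by Marcus \cite{Ma} and Mozes \cite{Mo}. If $\G$ is geometrically finite of infinite covolume, the Haar measure is dissipative for $N$, and its role passes to the Burger-Roblin measure $\mbr$. This measure is infinite. Up to scaling, it is the only $N$-invariant ergodic Radon measure not carried by a closed $NM$-orbit (\cite{Bu}, \cite{Ro}, \cite{Wi}). Its ergodicity under subgroups of $N$ was studied in \cite{MO2} and \cite{MS2}, and its ergodic averages in \cite{Sc}, \cite{MS} and \cite{Ed}. As far as we know, the problem of whether it is mixing has remained open, even for the horocycle flow on a convex cocompact surface. The aim of this paper is to solve this problem for all geometrically finite $\G$, and to find out what is left of the theorem of Marcus.

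\subsection{Mixing for geometrically finite groups}
For $\Psi_1,\Psi_2\in C_c(X)$ and $u\in\br^d$, set
$$C_u(\Psi_1,\Psi_2):=\int_X\Psi_1(x)\Psi_2(xn_u)\,d\mbr(x).$$
We use the following notion of mixing in infinite measure (cf. \cite{Kr}), which is also known as local mixing.

\begin{dfn}\label{dmix}
The flow $\{n_{tu}:t\in\br\}$, $u\neq0$, is {\it mixing} for $\mbr$ if there is a positive function $\alpha$ such that for all $\Psi_1,\Psi_2\in C_c(X)$,
$$\lim_{t\to\infty}\alpha(t)\,C_{tu}(\Psi_1,\Psi_2)=\mbr(\Psi_1)\,\mbr(\Psi_2).$$
\end{dfn}

\begin{thm}\label{main}
Let $\G$ be geometrically finite, and let $\kappa$ be the largest rank of a cusp, with $\kappa=0$ if there is none.
\begin{enumerate}
\item If $\delta>2\kappa/3$, there is $c_\G>0$ such that for all $\Psi_1,\Psi_2\in C_c(X)$,
$$\lim_{|u|\to\infty}|u|^{d-\delta}\,C_u(\Psi_1,\Psi_2)=c_\G\,\mbr(\Psi_1)\,\mbr(\Psi_2).$$
\item If $\delta=2\kappa/3$, the same holds with $|u|^{d-\delta}/\log|u|$ in place of $|u|^{d-\delta}$.
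\item If $\delta<2\kappa/3$, then no one-parameter subgroup of $N$ is mixing for $\mbr$. For non-negative $\Psi_i\in C_c(X)$ with $\mbr(\Psi_i)>0$, we have
$$C_u(\Psi_1,\Psi_2)\asymp|u|^{2\kappa-2\delta-d}\quad\text{as }|u|\to\infty .$$
\end{enumerate}
\end{thm}

Case (1) contains all convex cocompact groups, as well as the torsion-free subgroups of finite index in the Apollonian group. All three cases occur among the Fuchsian groups generated by $z\mapsto z+\lambda$ and $z\mapsto z/(\lambda z+1)$, $\lambda>2$, whose exponents fill the interval $(1/2,1)$. In case (3), the obstruction comes from orbits which shadow a closed horosphere.

On abelian covers of compact surfaces, the horocycle flow is known to be mixing for the {\it Haar} measure: see Flaminio and Ravotti \cite{FR}, and \cite{OP}, \cite{DNP} for the geodesic flow. There the correlations are matrix coefficients of a unitary representation of $G$. This is not so for the Burger-Roblin measure of a geometrically finite group of infinite covolume, which is not even quasi-invariant under $G$.

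\subsection{Groups with finite BMS measure}
Case (1) is part of a more general statement. Let $\mbms$ be the Bowen-Margulis-Sullivan measure on $X$, and let $\mu_x$ be the Patterson-Sullivan measure on the orbit $xN\simeq\br^d$. The normalizations are given in section \ref{s:triple}. Put
$$\tau_\G:=\int_X\mu_x\{|u|\le1\}\,d\mbms(x)\in(0,\infty],$$
and let $\omega_d$ be the area of the unit sphere of $\br^d$, with $\omega_1=2$.

\begin{thm}\label{fin}
Suppose that $|\mbms|<\infty$. If $\tau_\G<\infty$, then for all $\Psi_1,\Psi_2\in C_c(X)$,
$$\lim_{|u|\to\infty}|u|^{d-\delta}\,C_u(\Psi_1,\Psi_2)=\frac{\delta\,\tau_\G}{\omega_d\,|\mbms|^2}\,\mbr(\Psi_1)\,\mbr(\Psi_2).$$
If $\tau_\G=\infty$, the limit is $+\infty$ whenever $\Psi_i\ge0$ and $\mbr(\Psi_i)>0$.
\end{thm}

The integral $\tau_\G$ was introduced by Maucourant and Schapira \cite{MS}, in their work on Birkhoff integrals and on orbits in the plane. They proved that for a geometrically finite surface with cusps it is finite exactly when $\delta>2/3$, and they pointed out the condition $\delta>2\kappa/3$ in higher dimension. Their results concern averages over time, whereas mixing concerns a single time. We reach a single time by means of an exact formula, which expresses $C_u$ as an integral over triples of limit points.

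\subsection{Mixing of higher order}
A {\it configuration} is a tuple $v=(v_0,\dots,v_r)$ of distinct points of $\br^d$, with $r\ge1$.

\begin{thm}\label{mult}
For each $r\ge1$ there is $\e_r>0$, depending only on $r$ and $d$, with the following property. If $\G$ is geometrically finite and $0<\theta<\e_r$, then there are $\eta>0$ and a continuous function $W\ge0$ on configurations such that for all $\Psi_0,\dots,\Psi_r\in C_c^\infty(X)$, as $t\to\infty$,
$$t^{r(d-\delta)}\int_X\prod_{i=0}^r\Psi_i(xn_{tv_i})\,d\mbr(x)=W(v)\prod_{i=0}^r\mbr(\Psi_i)+O(t^{-\eta}),$$
uniformly for $v$ in compact sets. Moreover, for each compact set $\Omega$ of configurations there is $\e_\Omega>0$, independent of $\G$, such that $W>0$ on $\Omega$ whenever $\theta<\e_\Omega$.
\end{thm}

Groups with arbitrarily small $\theta>0$ exist in every dimension (see \cite{Mag}). Some dependence of $\theta$ on the order is necessary, because the theorem of Marcus fails in infinite volume:

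\begin{thm}\label{fail}
Let $\G$ be convex cocompact and not a lattice. There is a configuration $v$ such that for any $\Psi_i\in C_c(X)$, the integral in Theorem \ref{mult} is zero for all large $t$.
\end{thm}

The positivity of $W$ has a geometric consequence.

\begin{cor}\label{pattern}
For each finite set $F\subset\partial\bH^{d+1}$ there is $\e>0$ such that the limit set of every convex cocompact $\G$ with $\delta>d-\e$ contains a M\"obius image of $F$.
\end{cor}

\subsection{Multiple matrix coefficients for $L^2(\G\ba G)$}
We obtain Theorem \ref{mult} together with its counterpart for the Haar measure $dx$. Let $g^\pm$ be the endpoints of the geodesic defined by $g\in G$, and let $G^{(q)}$ be the set of $\mathbf g=(g_1,\dots,g_q)\in G^q$ for which the points $g_i^+$ are distinct.

\begin{thm}\label{haar}
Let $q\ge2$, and let $\G$ be geometrically finite with $\theta>0$ small enough in terms of $q$ and $d$. There are $\eta>0$ and a continuous function $W\ge0$ on $G^{(q)}$ such that for all $\Psi_1,\dots,\Psi_q\in C_c^\infty(X)$, as $s\to\infty$,
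$$e^{q(d-\delta)s}\int_X\prod_{i=1}^q\Psi_i(xg_ia_s)\,dx=W(\mathbf g)\prod_{i=1}^q\mbr(\Psi_i)+O(e^{-\eta s}),$$
uniformly on compact subsets of $G^{(q)}$. On any given compact subset, $W>0$ once $\theta$ is small enough.
\end{thm}

For $q=2$ the limit is due to Roblin \cite{Ro} and Winter \cite{Wi}, and the error term to Mohammadi and Oh \cite{MO}, under weaker hypotheses on $\delta$. For lattices, effective mixing of all orders was proved by Bj\"orklund, Einsiedler and Gorodnik \cite{BEG}.

We follow \cite{BEG} in arguing by induction on $q$, through an average along a one-parameter subgroup and the Cauchy-Schwarz inequality. Their exponent deteriorates with the spectral gap. Here the error has to beat a main term of size $e^{-q\theta s}$, and the gap may be much smaller than $\theta$. We therefore prove a bound in which one of the functions is a derivative along $N$, and whose exponent depends on $q$ and $d$ alone (Proposition \ref{key}). The finitely many complementary series near the trivial representation are then handled by a differential equation.

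\begin{rmk}
We do not know the best value of $\e_r$, nor whether $\e_\Omega$ can be taken to depend only on $r$ and $d$.
\end{rmk}

Section \ref{s:triple} contains the formula for $C_u$ and the proof of Theorem \ref{fin}. In section \ref{s:cusp} we analyze the cusps and prove Theorem \ref{main}. Section \ref{s:avg} collects estimates for averages along $N$, which are applied to multiple correlations in section \ref{s:key}. The results on higher orders are proved in section \ref{s:mult}.

\section{Correlations and triples of limit points}\label{s:triple}

In this section we assume that $|\mbms|<\infty$. This holds if $\G$ is geometrically finite \cite{Su2}.

\subsection{Notation and measures}
Let $K$ be the stabilizer of a base point $o\in\bH^{d+1}$ on the axis of $A$. We identify $M$ with $\SO(d)$ and parameterize $N$ so that
$$a_{-s}n_ua_s=n_{e^su},\qquad mn_um^{-1}=n_{mu},$$
and so that for each $g\in G$, the map $gn_ba_so\mapsto(b,e^{-s})$ is an isometry onto the upper half space. In these {\it $g$-coordinates}, $g^-=\infty$ and $(gn_b)^+=b$. Let $N^-$ be the contracting horospherical subgroup and $P:=MAN^-$, so that $(gp)^+=g^+$ for $p\in P$.

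Let $\{\nu_z:z\in\bH^{d+1}\}$ be the Patterson-Sullivan density. It has no atoms \cite{Ro}. The measure $\mu_g$ on $\br^d$ is defined in $g$-coordinates by
$$d\mu_g(b)=(1+|b|^2)^\delta\,d\nu_{go}(b).$$
It depends continuously on $g$, and only on $\G g$. By conformality,
\begin{equation}\label{scale}
\int f\,d\mu_{gn_ba_sm}=e^{\delta s}\int f\big(e^sm^{-1}(b'-b)\big)\,d\mu_g(b').
\end{equation}
Let $\hat\nu$ be the right $M$-invariant measure on $K$ which projects to $\nu_o$ under $k\mapsto k^-$. In the coordinates $x=kn_ba_s$,
\begin{equation}\label{meas}
d\mbms=d\hat\nu(k)\,d\mu_k(b)\,ds,\qquad d\mbr=e^{\theta s}\,d\hat\nu(k)\,db\,ds.
\end{equation}
We use the same symbol for a $\G$-invariant measure on $G$ and for the measure it induces on $X$. The measure $\mbms$ is $AM$-invariant, with support $\{x:x^\pm\in\Lambda\}$. The measure $\mbr$ is $NM$-invariant, with support $\{x:x^-\in\Lambda\}$, and
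\begin{equation}\label{brs}
\int\Psi(xa_s)\,d\mbr(x)=e^{-\theta s}\,\mbr(\Psi).
\end{equation}
The substitution $v=e^s(b'-b)$ in \eqref{scale} and \eqref{meas} shows that for Borel $F\ge0$ on $X\times\br^d$,
\begin{equation}\label{swap}
\iint F(x,v)\,d\mu_x(v)\,d\mbr(x)=\iint F(xn_{-v},v)\,dv\,d\mbms(x).
\end{equation}

For $\Phi\in C_c(X)$ we write $\langle\Phi\rangle:=\mbms(\Phi)/|\mbms|$. We recall a standard consequence of the mixing of the frame flow.

\begin{thm}\label{eq}
Let $g^-\in\Lambda$, $f\in C_c(\br^d)$ and $\Phi\in C_c(X)$. Uniformly for $h$ in compact subsets of $AM$,
$$\lim_{s\to\infty}\int f(b)\,\Phi(gn_ba_sh)\,d\mu_g(b)=\mu_g(f)\,\langle\Phi\rangle .$$
\end{thm}

\begin{proof}
On $gNP$, the measure $\mbms$ has the form $d\mu_g(b)\,d\sigma_b(p)$, where $\sigma_b$ is continuous in $b$ and has the identity in its support. Put $F(gn_bp)=f(b)\psi(p)/\sigma_b(\psi)$, where $\psi\in C_c(P)$ is a bump function at the identity. Conjugation by $a_{-s}$, $s\geq0$, does not expand $P$. So when $\psi$ has small support, $\int F(x)\Phi(xa_s)\,d\mbms$ is close to the integral in the statement with $h$ trivial, uniformly in $s\ge0$. Now $a_s$ is mixing for $\mbms$, by \cite{Ba} for $d=1$ and \cite[Theorem 1.1]{Wi} for $d\ge2$, and this gives the limit. Uniformity in $h$ follows from the equicontinuity of the translates of $\Phi$.
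\end{proof}

\subsection{The triple measure}
Fix a unit vector $\ue\in\br^d$, with stabilizer $M_1<M$. For $w\ne0$ choose $h_w\in a_{\log|w|}M$ such that
$$h_w^{-1}n_{\ue}h_w=n_w .$$
It is unique up to left multiplication by $M_1$. To $y\in G$ we attach the triple of distinct boundary points
$$(\xi,\eta_1,\eta_2):=(y^-,\,y^+,\,(yn_\ue)^+).$$
This identifies $G/M_1$ with the space of such triples.

When $d=1$ we take $\ue=1$. In that case, here and in section \ref{s:cusp}, the variables $u$, $w$ and $b_2-b_1$ are understood to be positive, and all triples have the corresponding cyclic order. Nothing is lost, as $C_{-u}(\Psi_1,\Psi_2)=C_u(\Psi_2,\Psi_1)$.

\begin{lem}\label{tri}
There is an $M_1$-invariant Radon measure $\mt$ on $X$ such that for all Borel $F\ge0$,
\begin{equation}\label{polar}
\iint F(x,w)\,d\mu_x(w)\,d\mbms(x)=\int|w|^{-\theta}\int_XF(yh_w,w)\,d\mt(y)\,dw .
\end{equation}
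Its total mass is $\delta\tau_\G/\omega_d$. In any $g$-coordinates, its lift to $G$ projects to a constant multiple of
\begin{equation}\label{dens}
\frac{d\mu_g(\xi)\,d\mu_g(\eta_1)\,d\mu_g(\eta_2)}{(|\xi-\eta_1|\,|\xi-\eta_2|\,|\eta_1-\eta_2|)^\delta}.
\end{equation}
\end{lem}

\begin{proof}
We work on $G$. Using the $M$-invariance of $\mbms$, write $x=kn_{b_1}a_sm$ and $w=e^sm^{-1}(b_2-b_1)$. By \eqref{scale} and \eqref{meas}, the measure on the left of \eqref{polar} is
$$|w|^\delta\,|b_1-b_2|^{-\delta}\,d\hat\nu(k)\,d\mu_k(b_1)\,d\mu_k(b_2)\,ds\,dm .$$
The diagonal $b_1=b_2$ is a null set. Off it, $a_sm=h_{b_2-b_1}^{-1}m_1h_w$ for a unique $m_1\in M_1$, and $ds\,dm=c\,|w|^{-d}\,dw\,dm_1$ with $c=c(d)>0$. Thus \eqref{polar} holds with
\begin{equation}\label{expl}
d\mt(y)=c\,\frac{d\hat\nu(k)\,d\mu_k(b_1)\,d\mu_k(b_2)\,dm_1}{|b_1-b_2|^{\delta}},\qquad y=kn_{b_1}h_{b_2-b_1}^{-1}m_1 .
\end{equation}
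By \eqref{polar}, this measure is $\G$-invariant. Taking $F=1_{\{|w|\le1\}}$ gives its mass on $X$. For $d=1$ we also use the symmetry $(x,w)\mapsto(xn_w,-w)$, which exchanges $b_1$ and $b_2$.

A M\"obius map $\gamma$ satisfies $|\gamma\xi-\gamma\eta|^2=|\gamma'(\xi)||\gamma'(\eta)||\xi-\eta|^2$. Hence \eqref{dens} is independent of $g$, and equals the same expression formed with $\nu_o$ and the visual metric $d_o$. In $k$-coordinates with $k^-=\xi$, we have $d_o(\xi,b)=(1+|b|^2)^{-1/2}$ and $d_o(b_1,b_2)=|b_1-b_2|\,d_o(\xi,b_1)\,d_o(\xi,b_2)$. Substituting these gives \eqref{expl}, up to the constant $c$.
\end{proof}

\subsection{A formula for correlations}
The next lemma is a form of Roblin's comparison \cite{Ro} of two measures which share their transversal to $N$. For $\rho\in C_c(\br^d)$ and $\Phi,\Phi_1,\Phi_2\in C_c(X)$, define
\begin{align*}
T_\rho\Phi(x)&:=\int\rho(v)\,\Phi(xn_v)\,d\mu_x(v),\\
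J_w(\Phi_1,\Phi_2)&:=\int_X\Phi_1(yh_w)\,\Phi_2(yn_\ue h_w)\,d\mt(y).
\end{align*}
Note that $T_\rho\Phi\in C_c(X)$.

\begin{lem}\label{test}
\begin{enumerate}
\item $\mbr(T_\rho\Phi)=\mbms(\Phi)\int\rho$.
\item For large $|u|$, with $w:=u+v_2-v_1$,
$$C_u(T_{\rho_1}\Phi_1,T_{\rho_2}\Phi_2)=\iint\rho_1(v_1)\rho_2(v_2)\,|w|^{-\theta}J_w(\Phi_1,\Phi_2)\,dv_1\,dv_2 .$$
\item Each $\Psi\in C_c(X)$ is a uniform limit of finite sums of functions $T_\rho\Phi$, with supports in a fixed compact set.
\item For each compact set there are $\rho,\Phi\ge0$ with $T_\rho\Phi\ge1$ on it. If $\Psi\ge0$ and $\mbr(\Psi)>0$, there are $\rho,\Phi\ge0$ with $T_\rho\Phi\le\Psi$ and $\mbr(T_\rho\Phi)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is a case of \eqref{swap}. By \eqref{swap} again, the left side of (2) is
$$\int\rho_1(v_1)\iint\Phi_1(x)\,\Phi_2(xn_w)\,\rho_2(w-u+v_1)\,d\mu_x(w)\,d\mbms(x)\,dv_1 .$$
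Now apply \eqref{polar} and the relation $h_wn_w=n_\ue h_w$.

For (3), we may work on $G$, since $T_\rho$ commutes with summation over $\G$. The open sets $gPN=\{x:x^-\ne g^+\}$ with $g^+\in\Lambda$ cover $G$. So it suffices to approximate $gpn_{-v}\mapsto\psi(p)\rho(v)$, where $g^+\in\Lambda$ and $\psi\in C_c(P)$. Let $\chi\ge0$ be a bump function at $0\in\br^d$. Then $\mu_{gp}(\chi)>0$, and for $\Phi(gpn_w):=\psi(p)\chi(w)/\mu_{gp}(\chi)$ we get
$$T_\rho\Phi(gpn_{-v})=\frac{\psi(p)}{\mu_{gp}(\chi)}\int\rho(v+w)\chi(w)\,d\mu_{gp}(w).$$
This tends uniformly to $\psi(p)\rho(v)$ as the support of $\chi$ shrinks.

For (4), let $x\in X$ and $v\in\supp\mu_x$, and take bump functions $\rho$ at $v$ and $\Phi$ at $xn_v$. Then $T_\rho\Phi$ is positive at $x$ and supported near $x$. If $x^-\in\Lambda$, then also $\mbms(\Phi)>0$. Both claims follow.
\end{proof}

\begin{cor}\label{red}
Let $\beta(t)$ be $1$ or $\log t$. Suppose that $J_w(\Phi_1,\Phi_2)/\beta(|w|)$ tends to $c\langle\Phi_1\rangle\langle\Phi_2\rangle$ as $|w|\to\infty$, for all $\Phi_i\in C_c(X)$. Then for all $\Psi_i\in C_c(X)$,
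$$\lim_{|u|\to\infty}\frac{|u|^\theta}{\beta(|u|)}\,C_u(\Psi_1,\Psi_2)=\frac{c}{|\mbms|^2}\,\mbr(\Psi_1)\,\mbr(\Psi_2).$$
\end{cor}

\begin{proof}
For $\Psi_i=T_{\rho_i}\Phi_i$ this follows from (1) and (2) of Lemma \ref{test}. In general use (3). By (4), the errors of approximation are dominated by arbitrarily small multiples of one fixed $T_\rho\Phi$.
\end{proof}

\subsection{Mixing when the triple measure is finite}

\begin{prop}\label{loc}
For $\chi,\Phi_1,\Phi_2\in C_c(X)$,
$$\lim_{|w|\to\infty}\int\chi(y)\,\Phi_1(yh_w)\,\Phi_2(yn_\ue h_w)\,d\mt(y)=\mt(\chi)\langle\Phi_1\rangle\langle\Phi_2\rangle .$$
\end{prop}

\begin{proof}
We may replace $\chi$ by a function on $G$ with small support, and use \eqref{expl} with a locally continuous choice of $b\mapsto h_b$. By dominated convergence we may fix $k$, with $k^-\in\Lambda$, and $m_1$. For $h:=h_{b_2-b_1}^{-1}m_1$, which stays in a compact subset of $AM$, we have
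$$yh_w=kn_{b_1}hh_w,\qquad yn_\ue h_w=kn_{b_2}hh_w .$$
Insert a fine partition of unity $\{f_i(b_1)f_j(b_2)\}$, and on each piece replace $h$ and $\chi(y)|b_1-b_2|^{-\delta}$ by constants. The error is small uniformly in $w$, because the $\Phi_i$ are uniformly continuous and conjugation by $h_w$ is an isometry of $AM$. Each piece is now a product of two integrals to which Theorem \ref{eq} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fin}]
If $\tau_\G<\infty$, then $\mt$ is finite, and Proposition \ref{loc} gives $J_w(\Phi_1,\Phi_2)\to|\mt|\langle\Phi_1\rangle\langle\Phi_2\rangle$. We conclude by Corollary \ref{red} and Lemma \ref{tri}. If $\tau_\G=\infty$, it gives $J_w(\Phi_1,\Phi_2)\to\infty$ whenever $\Phi_i\ge0$ and $\langle\Phi_i\rangle>0$. We conclude by Lemma \ref{test}(2) and (4).
\end{proof}

\section{Contribution of the cusps}\label{s:cusp}

Let $\G$ be geometrically finite. We refer to \cite{Bo} for the structure of its cusps.

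\subsection{Triples in a cusp}
Fix a parabolic fixed point of rank $j$. We use $g$-coordinates in which it is $g^-=\infty$, and write $\mu=\mu_g$. Its stabilizer $\G_\infty$ acts on $\br^d$ by Euclidean isometries preserving $\mu$. If $m_\gamma$ is the linear part of $\gamma\in\G_\infty$, then
\begin{equation}\label{per}
gn_{\gamma b}=\gamma gn_bm_\gamma^{-1}.
\end{equation}
We may choose $g$ so that $\G_\infty$ preserves a linear subspace $\mathcal L$ of dimension $j$. A subgroup of finite index acts on $\mathcal L$ by a lattice of translations, and $\supp\mu$ lies within bounded distance of $\mathcal L$. Hence there is $f\in C_c(\br^d)$, $f\ge0$, with $\sum_{\gamma\in\G_\infty}f\circ\gamma^{-1}=1$ on $\supp\mu$. It also follows that every ball of radius $R\ge1$ has $\mu$-measure $O(R^j)$, and that for some $c_0>0$ and all $\psi\in C_c(\br^d)$,
\begin{equation}\label{leb}
\lim_{H\to\infty}H^{-j}\int\psi\Big(\frac{\eta-\xi}{H}\Big)\,d\mu(\eta)=c_0\int_{\mathcal L}\psi ,
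\end{equation}
uniformly for $\xi\in\supp f$. Since $\nu_{go}$ is finite, \eqref{leb} implies $2\delta>j$.

For $y\in G$ with triple $(\xi,\eta_1,\eta_2)$ in $\br^d$, put $l_i=|\xi-\eta_i|$ for $i=1,2$ and $l_0=|\eta_1-\eta_2|$. Let $l_{\min}$ and $l_{\max}$ be the least and the greatest of these three numbers. Let $t=|w|$. After inversion in the unit sphere about $\xi$, the base points of $yh_w$ and $yn_\ue h_w$ lie above the images of $\eta_1$ and $\eta_2$ at height $1/D$, where $D:=t\,l_1l_2/l_0$. Inverting back, we find that their heights are
\begin{equation}\label{height}
\big(D^{-1}+D\,l_i^{-2}\big)^{-1},\qquad i=1,2 .
\end{equation}
In particular $yo$ has height $l_0l_1l_2/(l_0^2+l_2^2)\asymp l_{\min}$. So for a large constant $H_0$, the set
$$E:=\G_\infty\ba\{y:\ l_{\min}\ge H_0\}$$
embeds in $X$, and the sets $E$ of the finitely many cusps are disjoint. The support of $\mt$ lies over the convex core. Hence, up to a null set, the part of it outside these sets is relatively compact.

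\begin{lem}\label{size}
\begin{enumerate}
\item For $H\ge H_0$ and $Q\ge1$,
$$\mt\{y\in E:\ H\le l_{\min}<2H,\ \ l_{\max}\ge QH\}\ll Q^{j-2\delta}H^{2j-3\delta}.$$
\item Let $\Phi_1,\Phi_2\in C_c(X)$ and let $|w|$ be large. If $y\in E$ and $\Phi_1(yh_w)\Phi_2(yn_\ue h_w)\ne0$, then $l_{\min}\ll|w|$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the triples with $H\le l_{\min}<2H$ and $R\le l_{\max}<2R$. Modulo $\G_\infty$, one end of the shortest side lies in $\supp f$. The other two vertices lie in balls of measure $O(H^j)$ and $O(R^j)$, and the density \eqref{dens} is $O(H^{-\delta}R^{-2\delta})$. Summing over dyadic $R\ge QH$ proves (1).

In (2), both heights \eqref{height} are bounded above. Since $D\ge tH_0/2$ is large, we get $D\gg l_i^2$ for $i=1,2$. Hence $t/l_0=D/(l_1l_2)\gg1$.
\end{proof}

\subsection{Equidistribution at a given depth}
Let $\mathcal Z$ be the set of $z=(z_1,z_2)$ such that $(0,z_1,z_2)$ is a triple of distinct points of $\br^d$. For $\chi\in C_c(\mathcal Z)$ and large $H$, define a function on $E$ by
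$$\chi_H(y):=\chi(z),\qquad\text{where } z_i=(\eta_i-\xi)/H .$$
By \eqref{dens} and \eqref{leb}, there is $c_1>0$ such that as $H\to\infty$,
\begin{equation}\label{cchi}
H^{3\delta-2j}\,\mt(\chi_H)\to c(\chi):=c_1\int_{\mathcal L\times\mathcal L}\frac{\chi(z)\,dz}{(|z_1|\,|z_2|\,|z_1-z_2|)^\delta}.
\end{equation}

\begin{prop}\label{deep}
Let $\Phi_1,\Phi_2\in C_c(X)$. As $\min(H,|w|/H)\to\infty$,
$$H^{3\delta-2j}\int_E\chi_H(y)\,\Phi_1(yh_w)\,\Phi_2(yn_\ue h_w)\,d\mt(y)\to c(\chi)\langle\Phi_1\rangle\langle\Phi_2\rangle .$$
\end{prop}

\begin{proof}
We may assume that near $\supp\chi$ there is a smooth map $z\mapsto y(z)\in G$ such that $gy(z)$ has triple $(0,z_1,z_2)$. The elements with triple $(\xi,\eta_1,\eta_2)$ are then $y=gn_\xi a_{-\log H}\,y(z)m_1$, with $m_1\in M_1$. Write
$$y(z)m_1\in n_{z_1}h_1N^-,\qquad y(z)m_1n_\ue\in n_{z_2}h_2N^-,$$
where $h_i=h_i(z,m_1)\in AM$ is smooth and the $N^-$-components are bounded. If $h_w=a_{\log t}m$, the two points $yh_w$ and $yn_\ue h_w$ are therefore within $O(1/t)$ of
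\begin{equation}\label{pts}
gn_{\eta_i}\,a_{\log(t/H)}\,h_i(z,m_1)\,m,\qquad i=1,2 .
\end{equation}

We integrate over $E$ by inserting the factor $f(\xi)$ in \eqref{dens}. Fix $\xi$ and $m_1$, and insert the partition of unity $\{f(\gamma_1^{-1}\eta_1)f(\gamma_2^{-1}\eta_2):\gamma_i\in\G_\infty\}$. Only $O(H^{2j})$ pieces contribute, and on each of them $z$ varies by $O(1/H)$. So on each piece we may replace $h_1,h_2$ and $\chi(z)(|z_1||z_2||z_1-z_2|)^{-\delta}$ by constants. This changes the normalized integral by $o(1)$. By \eqref{per}, each piece becomes a constant times
$$\prod_{i=1}^2\int f(b)\,\Phi_i\big(gn_ba_{\log(t/H)}h_i'\big)\,d\mu(b),$$
with $h_i'=m_{\gamma_i}^{-1}h_im$ in a fixed compact subset of $AM$. By Theorem \ref{eq}, this product is $\mu(f)^2\langle\Phi_1\rangle\langle\Phi_2\rangle+o(1)$, uniformly over all pieces. The normalized integral is thus $\langle\Phi_1\rangle\langle\Phi_2\rangle H^{3\delta-2j}\mt(\chi_H)+o(1)$, and \eqref{cchi} applies.
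\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{size}(1), a cusp of rank $j<3\delta/2$ has finite $\mt$-measure. So (1) follows from Theorem \ref{fin}. In the other cases we write $t=|w|$.

\medskip
\noindent{\bf The case $\delta=2\kappa/3$.}
The complement of the cusps of rank $\kappa$ contributes $O(1)$ to $J_w$. Consider a cusp of rank $\kappa$. Fix $\psi\in C_c((1,2))$ with $\psi\ge0$ and $\int\psi(H)\,dH/H=1$. Fix also a non-increasing continuous function $\psi_0$ on $[0,\infty)$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $Q\geq 2$, let
$$\chi^Q:=\psi(l_{\min})\,\psi_0\big(l_{\max}/(Q\,l_{\min})\big)\in C_c(\mathcal Z),$$
where the side lengths are those of $(0,z_1,z_2)$. By Lemma \ref{size}(1) and \eqref{cchi}, $c(\chi^Q)$ increases to some $c_E\in(0,\infty)$ as $Q\to\infty$.

For large $R$, the function $\int_R^{t/R}\chi^Q_H\,dH/H$ on $E$ takes values in $[0,1]$. It equals $1$ where $2R\le l_{\min}\le t/R$ and $l_{\max}\le Q\,l_{\min}$. By Lemma \ref{size} and Proposition \ref{deep}, the contribution of $E$ to $J_w(\Phi_1,\Phi_2)$ is therefore
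$$\Big(c(\chi^Q)\langle\Phi_1\rangle\langle\Phi_2\rangle+o(1)+O(Q^{\kappa-2\delta})\Big)\log t+O_R(1),$$
where $o(1)\to0$ as $R\to\infty$ for fixed $Q$. Divide by $\log t$, and let $t$, $R$ and $Q$ tend to infinity in this order. We obtain $J_w/\log t\to(\sum_Ec_E)\langle\Phi_1\rangle\langle\Phi_2\rangle$, and Corollary \ref{red} gives (2).

\medskip
\noindent{\bf The case $\delta<2\kappa/3$.}
Lemma \ref{size} gives $J_w(\Phi_1,\Phi_2)\ll t^{2\kappa-3\delta}$. Suppose that $\Phi_i\ge0$ and $\langle\Phi_i\rangle>0$. In a cusp of rank $\kappa$, choose $0\le\chi\le1$ with $c(\chi)>0$. By Proposition \ref{deep}, there are $R,c>0$ such that for all large $t$,
\begin{equation}\label{low}
J_w(\Phi_1,\Phi_2)\ge\int_E\chi_{t/R}(y)\,\Phi_1(yh_w)\,\Phi_2(yn_\ue h_w)\,d\mt(y)\ge c\,t^{2\kappa-3\delta}.
\end{equation}
Together with Lemma \ref{test}(2) and (4), these bounds give the order of magnitude stated in (3).

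Now take $\Phi_1=\Phi_2=\Phi$. By \eqref{pts} and \eqref{per}, the integral in \eqref{low} evaluates $\Phi$ only within $O(1/t)$ of a compact set
$$Y=\{\G gn_ba_{\log R}h:\ b\in\supp f,\ h\in\mathcal H\},$$
where $\mathcal H\subset AM$ is compact and independent of $t$. As $\nu_o$ has no atoms, $\mbms(Y)=0$. So there are functions $0\le\Phi'\le\Phi$ in $C_c(X)$ which agree with $\Phi$ near $Y$ and have $\langle\Phi'\rangle$ arbitrarily small. For large $t$, \eqref{low} holds for $\Phi'$ with the same $c$. Fixing a non-zero $\rho\ge0$, we deduce that
$$\liminf_{|u|\to\infty}\frac{C_u(T_\rho\Phi',T_\rho\Phi')}{C_u(T_\rho\Phi,T_\rho\Phi)}\ge c'$$
with $c'>0$ independent of $\Phi'$. Along a mixing one-parameter subgroup, this ratio would tend to $(\langle\Phi'\rangle/\langle\Phi\rangle)^2$. Hence no such subgroup exists. \qed

\section{Horospherical averages in $L^2(\G\ba G)$}\label{s:avg}

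From here through subsection \ref{ss:br}, $\G$ is geometrically finite and $0<\theta<1/4$. In this section and the next, {\it implied constants do not depend on $\G$ or on the normalization of the Haar measure}, unless we indicate otherwise.

Let $\partial_A$ and $\partial_u$ be the derivatives along $\{a_s\}$ and $\{n_{tu}\}$. We regard them as elements of $\mathfrak g=\operatorname{Lie}(G)$. Let $\cS_{p,\ell}(F)$ be the sum of $\|DF\|_{L^p(X)}$ over the monomials $D$ of degree at most $\ell$ in a fixed basis of $\mathfrak g$, and put
$$\cN_\ell:=\cS_{2,\ell}+\cS_{\infty,\ell}.$$
We write $g.F(x)=F(xg)$. As $\|\Ad n_u\|\ll(1+|u|)^2$, the action of $n_u$ increases $\cS_{p,\ell}$ by a factor $O((1+|u|)^{2\ell})$.

Fix a smooth probability density $\varrho$ supported in the unit ball of $\br^d$. For $L\ge1$, set
$$\cA_LF:=\int\varrho(u)\,n_{Lu}.F\,du .$$
Let $\ue_1,\dots,\ue_d$ be the standard basis, and let $F_i':=-\int\varrho(u)Lu_i\int_0^1n_{\tau Lu}.F\,d\tau\,du$. Then
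\begin{equation}\label{cob}
F-\cA_LF=\sum_{i=1}^d\partial_{\ue_i}F_i',\qquad\cS_{p,\ell}(F_i')\ll L^{2\ell+1}\cS_{p,\ell}(F).
\end{equation}

\subsection{Complementary series near the trivial representation}
The spectrum of the Laplacian on $\G\ba\bH^{d+1}$ is discrete below $d^2/4$ \cite{LP}. Its bottom is the simple eigenvalue $\delta\theta$, with the square integrable eigenfunction $\phi(x):=|\nu_{xo}|$ (\cite{Su1}, \cite{Su2}). Let $\theta_j(d-\theta_j)$, with
$$\theta=\theta_0<\theta_1\le\dots\le\theta_J<1/4,$$
be all the eigenvalues with parameter below $1/4$. Accordingly,
$$L^2(X)=\mathcal H_0\oplus\dots\oplus\mathcal H_J\oplus\mathcal W,$$
where $\mathcal H_j$ is the spherical complementary series of parameter $d-\theta_j$. Non-spherical complementary series have parameter at most $d-1$ \cite{Hi}. So $\mathcal W$ weakly contains neither the trivial representation nor a complementary series of parameter greater than $d-1/4$. By \cite[\S3.6]{MO}, which builds on \cite{Sh}, there is $\ell$ such that the smooth vectors of any such representation satisfy
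\begin{equation}\label{decay}
|\langle a_s.F,F'\rangle|\ll e^{-s/5}\,\cS_{2,\ell}(F)\,\cS_{2,\ell}(F'),\qquad s\ge0 .
\end{equation}
This class of representations is closed under direct sums, so the constant is uniform.

We realize $\mathcal H_j$ in the usual non-compact model (cf. \cite{KS}), on functions $f$ on $\br^d$ with
$$\|f\|^2=\int|\hat f(\zeta)|^2\,|\zeta|^{2\theta_j-d}\,d\zeta .$$
Here $N$ acts by translations and $a_s.f(b)=e^{(d-\theta_j)s}f(e^sb)$. The smooth vectors are the functions $f=(1+|b|^2)^{\theta_j-d}\tilde f$ with $\tilde f$ smooth on the sphere, and $K$ acts by rotating $\tilde f$. For a smooth vector $F\in L^2(X)$ with component $f_j$ in $\mathcal H_j$, put $I_j(F):=\int f_j(b)\,db$. Then
\begin{equation}\label{eig}
I_j(\partial_AF)=-\theta_jI_j(F),\qquad I_0(\phi)\ne0 .
\end{equation}

\begin{lem}\label{avg}
There is $\ell_0=\ell_0(d)$ such that for all smooth vectors $F\in L^2(X)$:
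\begin{enumerate}
\item if $I_j(F)=0$ for all $j$, then $\|\cA_LF\|_2\ll L^{-1/5}\cS_{2,\ell_0}(F)$;
\item in general, $\|\cA_L\partial_AF\|_2\ll\|F\|_2+L^{-1/5}\cS_{2,\ell_0}(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
By orthogonality, it suffices to prove (1) in each summand. In $\mathcal W$, the Cartan decomposition of $n_u$ and \eqref{decay} give $|\langle n_u.F,F\rangle|\ll(1+|u|)^{-2/5}\cS_{2,\ell}(F)^2$, and the claim follows by expanding $\|\cA_LF\|_2^2$.

For $f\in\mathcal H_j$, the Cauchy-Schwarz inequality gives $|f(0)|\ll\int|\hat f|\ll\cS_{2,d+1}(f)$. Applying this to the $K$-translates of $f$, we get
$$|f(b)|\ll(1+|b|^2)^{\theta_j-d}\,\cS_{2,d+1}(f).$$
Since $d-2\theta_j\geq1/2$, it follows that $\int|b|^{1/4}|f(b)|\,db\ll\cS_{2,d+1}(f)$. If $\int f=0$, then $|\hat f(\zeta)|\ll|\zeta|^{1/4}\cS_{2,d+1}(f)$, and so
$$\|\cA_Lf\|^2\ll\cS_{2,d+1}(f)^2\int|\hat\varrho(L\zeta)|^2\,|\zeta|^{1/2+2\theta_j-d}\,d\zeta\ll L^{-1/2}\,\cS_{2,d+1}(f)^2 .$$

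For (2), let $F'=\sum_j\theta_jf_j$. Then $\|DF'\|_2\le\|DF\|_2$ for every monomial $D$, and by \eqref{eig} part (1) applies to $\partial_AF+F'$. It remains to increase $\ell_0$ by one.
\end{proof}

The following lemma takes the place of a spectral gap in section \ref{s:key}.

\begin{lem}\label{prod}
Let $F,F'$ have all their derivatives in $L^2\cap L^\infty$. For a unit vector $\ue$ and $h\in\br$ with $|h|\ge1$,
$$\big\|\cA_L\big(\partial_\ue F'\cdot n_{h\ue}.F\big)\big\|_2\ll\big(|h|^{-1}+|h|^{2\ell_0}L^{-1/5}\big)\,\cN_{\ell_0}(F')\,\cN_{\ell_0}(F).$$
\end{lem}

\begin{proof}
Put $\Phi=F'\cdot n_{h\ue}.F$. As $\Ad(n_{h\ue})\partial_A=\partial_A+h\partial_\ue$, we have $(\partial_A+h\partial_\ue)(n_{h\ue}.F)=n_{h\ue}.(\partial_AF)$. The Leibniz rule gives
$$h\,\partial_\ue F'\cdot n_{h\ue}.F=\partial_A\Phi+h\,\partial_\ue\Phi-\partial_AF'\cdot n_{h\ue}.F-F'\cdot n_{h\ue}.(\partial_AF).$$
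Assume $\cN_{\ell_0}(F)=\cN_{\ell_0}(F')=1$. Then $\Phi$ and the last two terms have $L^2$-norm $O(1)$, and $\cS_{2,\ell_0}(\Phi)\ll|h|^{2\ell_0}$. Integration by parts gives $\|\cA_L\partial_\ue\Phi\|_2\ll L^{-1}$, and Lemma \ref{avg}(2) gives $\|\cA_L\partial_A\Phi\|_2\ll1+|h|^{2\ell_0}L^{-1/5}$. Now divide by $h$.
\end{proof}

\subsection{The base eigenfunction}
Set $\phi':=(\partial_A+\theta)\phi$. Differentiating the Poisson integral which defines $\phi$, we see that $|D\phi|\ll_D\phi$ for each monomial $D$.

\begin{lem}\label{phi}
Let $2\le q<d/\theta$. With constants which may depend on $q$:
\begin{enumerate}
\item $\phi\in L^q(X)$;
\item $\|Z\phi\|_q\ll\theta^{1/q}\|Z\|\,\|\phi\|_q$ for $Z\in\mathfrak g$;
\item $\|\cA_L\phi'\|_q\ll L^{-1/4}\|\phi\|_q$;
\item there is $c_2>0$ such that for all $\Psi\in C_c(X)$,
$$\lim_{s\to\infty}e^{\theta s}\int\phi(xa_{-s})\Psi(x)\,dx=c_2\,\mbr(\Psi).$$
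\end{enumerate}
\end{lem}

\begin{proof}
(1) In a cusp of rank $j$, at height $y\ge1$,
$$\phi(b,y)=\int\Big(\frac{y}{y^2+|b-\eta|^2}\Big)^\delta d\mu(\eta)\ll_\G y^{j-\delta}.$$
Also, the nearest point projection to the convex core does not decrease $\phi$. So $\phi$ is bounded outside the cusps of rank $d$. In those cusps it is $O_\G(y^\theta)$, and the volume element is $y^{-d-1}dy\,db$. As $\phi\in L^2$, the claim follows.

(2) Integration by parts gives $(q-1)\int|\nabla\phi|^2\phi^{q-2}=\delta\theta\int\phi^q$. This is justified by cutting off, since $|\nabla\phi|\ll\phi\in L^q$. Now use $|\nabla\phi|^q\ll|\nabla\phi|^2\phi^{q-2}$.

(3) The eigenvalue equation reads $(\partial_A+\delta)\phi'=-\Delta_N\phi$, where $\Delta_N=\sum\partial_{\ue_i}^2$. Integrating it along $A$, in the manner of \cite{Bu}, we get for $T\ge0$
$$\phi'=e^{-\delta T}a_{-T}.\phi'-\int_0^Te^{(2-\delta)s}\,\Delta_N(a_{-s}.\phi)\,ds .$$
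The operator $\cA_L\Delta_N$ has norm $O(L^{-2})$ on $L^q$. Take $e^T=L^{1/2}$, and recall that $\delta>3/4$.

(4) By \eqref{meas}, $\mbr$ is the $M$-invariant lift of $d\!\operatorname{vol}(z)\,d\nu_z(x^-)$, where $z=xo$. On the other hand,
$$\phi(xa_{-s})=\int(\cosh s-\sinh s\cos\alpha)^{-\delta}\,d\nu_z(\xi),$$
where $\alpha$ is the angle at $z$ between $\xi$ and $x^-$. Since $2\delta>d$, the kernel $e^{\theta s}(\cosh s-\sinh s\cos\alpha)^{-\delta}$ concentrates at $\alpha=0$, and its integral over the sphere tends to a finite positive limit.
\end{proof}

\section{Multiple correlations without a spectral gap}\label{s:key}

Fix $q\ge2$ and a compact set $\Omega\subset G^{(q)}$. Implied constants may now depend on $\Omega$. For $\mathbf g\in\Omega$ and real numbers $s_1,\dots,s_q$ with
$$s_1\ge s_i\ge0\quad\text{for all }i,$$
we consider
$$\cM(F_1,\dots,F_q):=\int_X\prod_{i=1}^qF_i(xg_ia_{s_i})\,dx .$$

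\subsection{The basic estimate}

\begin{prop}\label{key}
There are $\sigma>0$ and $\ell$, depending only on $q$ and $d$, such that for every unit vector $\ue$ and all $F_i$ whose derivatives all lie in $L^2\cap L^\infty$,
$$|\cM(\partial_\ue F_1,F_2,\dots,F_q)|\ll e^{-\sigma s_1}\prod_{i=1}^q\cN_\ell(F_i).$$
\end{prop}

\begin{proof}
We may assume that the $F_i$ are real and that $\cN_\ell(F_i)=1$, with $\ell$ as large as the argument requires. Let $\mathfrak p=\operatorname{Lie}(P)$. The stabilizer of $g_q^+$ is transitive on the rest of the sphere. So there is $Z\in\Ad(g_q)\mathfrak p$, of norm $O(1)$, with $\Ad(g_1^{-1})Z\in\partial_\ue+\mathfrak p$. Then
$$Z_i:=e^{-s_1}\Ad(a_{-s_i}g_i^{-1})Z=\partial_{w_i}+O(e^{-s_1}),$$
where $w_1=\ue$, $w_q=0$ and $|w_i|\ll1$. The substitution $x\mapsto x\exp(he^{-s_1}Z)$ shows that $\cM$ is unchanged when, for every $i$, its $i$-th argument is translated by $\exp(hZ_i)$.

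If $q=2$, we differentiate at $h=0$ and get $\cM(Z_1F_1,F_2)=-\cM(F_1,Z_2F_2)$. This gives the claim with $\sigma=1$.

Let $q\ge3$, and assume the claim for $q-1$, with parameters $\sigma'$ and $\ell'$. Let $\cM'$ be the form defined by the first $q-1$ of the pairs $(g_i,s_i)$. Put $E_1=\partial_\ue F_1$ and $E_i=F_i$ for $i\ge2$. Let $1\le H\le e^{s_1/3}$. For $0\le h\le H$, the path $\exp(-h\partial_{w_i})\exp(hZ_i)$ has logarithmic derivative $\Ad(n_{-hw_i})(Z_i-\partial_{w_i})=O(H^2e^{-s_1})$. So it stays within $O(H^3e^{-s_1})$ of the identity, and
$$\cM(E_1,\dots,E_q)=\frac1H\int_0^H\cM(n_{hw_1}.E_1,\dots,n_{hw_{q-1}}.E_{q-1},E_q)\,dh+O(H^3e^{-s_1}).$$
We remove $E_q$ by the Cauchy-Schwarz inequality. With $B_i:=n_{hw_i}.E_i\cdot n_{h'w_i}.E_i$, this gives
\begin{equation}\label{cs}
|\cM(E_1,\dots,E_q)|^2\ll\frac1{H^2}\int_0^H\!\!\int_0^H|\cM'(B_1,\dots,B_{q-1})|\,dh\,dh'+H^6e^{-2s_1}.
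\end{equation}
Here $\|B_i\|_2+\|B_i\|_\infty\ll1$ and $\cN_{\ell'}(B_i)\ll H^{2\ell'}$. Decompose $B_1$ by \eqref{cob}. To the term $\cA_LB_1$ we apply H\"older's inequality, with $B_2$ in $L^2$. To the other terms we apply the induction hypothesis. We obtain
$$|\cM'(B_1,\dots,B_{q-1})|\ll\|\cA_LB_1\|_2+L^{2\ell'+1}H^{2\ell'q}e^{-\sigma's_1}.$$
Now $B_1$ is an $N$-translate of $\partial_\ue F_1\cdot n_{(h'-h)\ue}.E_1$. By Lemma \ref{prod},
$$\|\cA_LB_1\|_2\ll(1+|h-h'|)^{-1}+H^{2\ell_0}L^{-1/5}.$$
Take $L=H^{10\ell_0+5}$. The right side of \eqref{cs} is then
$$\ll H^{-1/2}+H^Ce^{-\sigma's_1}+H^6e^{-2s_1},$$
with $C=C(q,d)$. The choice $H=e^{cs_1}$, with $c=c(q,d)>0$ small, completes the induction.
\end{proof}

By mollification, the proposition extends to functions having only $\ell$ derivatives in $L^2\cap L^\infty$.

\subsection{Passage to $L^q$-norms}
The norms $\cN_\ell$ are not suited to $\phi$, which may be unbounded. We replace them by exploiting the freedom to rescale the Haar measure.

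\begin{prop}\label{lq}
There are $\sigma>0$ and $\ell$, depending only on $q$ and $d$, such that for all smooth $F_i$,
$$|\cM(\partial_\ue F_1,F_2,\dots,F_q)|\ll e^{-\sigma s_1}\prod_{i=1}^q\cS_{q,\ell}(F_i).$$
\end{prop}

\begin{proof}
Let $\sigma_1,\ell_1$ be given by Proposition \ref{key}, and write $\pi(f)F=\int_Gf(g)\,g.F\,dg$. Let $D$ be a high power of an elliptic element of the enveloping algebra. Cutting off a local fundamental solution of $D$, we find $f',f''\in C_c^{\ell_1}(G)$ with $F=\pi(f')DF+\pi(f'')F$ for all smooth $F$. So it suffices to bound
$$\widetilde\cM(F_1,\dots,F_q):=\cM(\partial_\ue\pi(f_1)F_1,\pi(f_2)F_2,\dots,\pi(f_q)F_q),\qquad f_i\in\{f',f''\},$$
by $O(e^{-\sigma s_1}\prod\|F_i\|_q)$.

Suppose first that $|F_i|\le1$ and that $F_i$ vanishes off a set of measure $2^{j_i}$. Let $j_-$ and $j_+$ be the least and the greatest of the $j_i$. Estimating one factor in $L^1$ gives $|\widetilde\cM|\ll2^{j_-}$. For the Haar measure $2^{-j_+}dx$ we have $\cN_{\ell_1}(\pi(f_i)F_i)\ll1$, so Proposition \ref{key} gives $|\widetilde\cM|\ll2^{j_+}e^{-\sigma_1s_1}$. Put $\sigma=\sigma_1/2q$. A weighted geometric mean of the two bounds is
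$$|\widetilde\cM|\ll e^{-\sigma s_1}\,2^{j_-+(j_+-j_-)/2q}\le e^{-\sigma s_1}\,2^{-(j_+-j_-)/2q}\prod_i2^{j_i/q}.$$

In general we use an atomic decomposition, as in \cite{KT}. Cutting the decreasing rearrangement of $|F_i|$ at the points $2^j$, we write $F_i=\sum_{j\in\mathbb Z}b_{i,j}2^{-j/q}F_{i,j}$. Here $|F_{i,j}|\le1$, $F_{i,j}$ vanishes off a set of measure $2^j$, $b_{i,j}\geq0$, and $\sum_jb_{i,j}^q\ll\|F_i\|_q^q$. Then
$$|\widetilde\cM(F_1,\dots,F_q)|\ll e^{-\sigma s_1}\sum_{j_1,\dots,j_q}2^{-(j_+-j_-)/2q}\prod_ib_{i,j_i}.$$
Apply H\"older's inequality to the sum over $j_1$ with the differences $j_i-j_1$ fixed, and then sum over the differences.
\end{proof}

\begin{cor}\label{fast}
There are $\sigma>0$ and $\ell$, depending only on $q$ and $d$, with the following property. If $\|\cA_LF_1\|_q\le B\,L^{-1/(5q)}$ for all $L\ge1$, then
$$|\cM(F_1,\dots,F_q)|\ll e^{-\sigma s_1}\big(B+\cS_{q,\ell}(F_1)\big)\prod_{i\ge2}\cS_{q,\ell}(F_i).$$
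\end{cor}

\begin{proof}
Decompose $F_1$ by \eqref{cob}, with $L$ a small power of $e^{s_1}$. Apply H\"older's inequality to the term $\cA_LF_1$ and Proposition \ref{lq} to the others.
\end{proof}

\section{Mixing of higher order}\label{s:mult}

\subsection{Asymptotics of multiple matrix coefficients}
Let $\sigma$ be as in Corollary \ref{fast}, and assume that
$$0<\theta<\min\Big(\frac14,\ \frac d{2q},\ \frac\sigma{2q}\Big).$$
Write $\cM_s$ for the form $\cM$ with all $s_i$ equal to $s$. Corollary \ref{fast} then applies to any one of its arguments. Let $V$ be the space of smooth functions on $X$ whose derivatives all lie in $L^2\cap L^{2q}$. It contains $C_c^\infty(X)$ and $\phi$. For $F\in V$, put $I(F):=I_0(F)/I_0(\phi)$.

\begin{thm}\label{asym}
There are $\eta>0$ and a continuous function $W_0\ge0$ on $G^{(q)}$ such that for all $F_i\in V$,
$$e^{q\theta s}\cM_s(F_1,\dots,F_q)=W_0(\mathbf g)\prod_{i=1}^qI(F_i)+O(e^{-\eta s})$$
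for $\mathbf g\in\Omega$, with a constant depending on $\G$, $\Omega$ and the $F_i$. If $\theta$ is small enough in terms of $\Omega$, then $W_0>0$ on $\Omega$.
\end{thm}

\begin{proof}
We start with $R(s):=e^{q\theta s}\cM_s(\phi,\dots,\phi)$. Its derivative is a sum of $q$ terms $e^{q\theta s}\cM_s(\phi,\dots,\phi',\dots,\phi)$. By Lemma \ref{phi}(3) and Corollary \ref{fast},
\begin{equation}\label{der}
|R'(s)|\le C_\Omega\,e^{-\sigma s/2}\|\phi\|_q^q ,
\end{equation}
where $C_\Omega$ does not depend on $\G$. So $R(s)$ converges exponentially fast, and uniformly on $\Omega$, to a limit $W_0(\mathbf g)\ge0$, which is therefore continuous.

By \eqref{der} there is $s_0$, depending only on $\Omega$, with $|W_0-R(s_0)|\le\frac14\|\phi\|_q^q$. By Lemma \ref{phi}(2), $\|(g_ia_{s_0}).\phi-\phi\|_q\ll_\Omega\theta^{1/q}\|\phi\|_q$. H\"older's inequality then gives
$$R(s_0)\ge\big(1-O_\Omega(\theta^{1/q})\big)\|\phi\|_q^q .$$
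This proves the last assertion.

Now let $V_0\subset V$ be the common kernel of $I_0,\dots,I_J$. For $F\in V_0$, Lemma \ref{avg}(1) and interpolation between $L^2$ and $L^{2q}$ give $\|\cA_LF\|_q\ll_FL^{-1/(5(q-1))}$. By Corollary \ref{fast},
\begin{equation}\label{v0}
\cM_s(F_1,\dots,F_q)=O(e^{-\sigma s})\quad\text{if some $F_i$ belongs to $V_0$}.
\end{equation}
By \eqref{eig}, $\partial_A$ is diagonalizable on the finite dimensional space $V/V_0$. Lift an eigenbasis to functions $E_0=\phi,E_1,\dots,E_{J'}\in V$. Thus $(\partial_A+\vartheta_j)E_j\in V_0$, where $\vartheta_0=\theta$, while $\vartheta_j\ge\theta_1>\theta$ and $I(E_j)=0$ for $j\ge1$. By \eqref{v0},
$$\Big(\frac d{ds}+\vartheta_{j_1}+\dots+\vartheta_{j_q}\Big)\cM_s(E_{j_1},\dots,E_{j_q})=O(e^{-\sigma s}).$$
Take $0<\eta<\sigma/2$, with $\eta<\theta_1-\theta$ if $J\geq1$. Integrating, we get $\cM_s(E_{j_1},\dots,E_{j_q})=O(e^{-(q\theta+\eta)s})$ unless all $j_i$ are $0$. Finally, each $F_i$ is the sum of $I(F_i)\phi$, a combination of $E_1,\dots,E_{J'}$, and an element of $V_0$. The theorem follows by multilinearity.
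\end{proof}

As in \cite{MO}, we identify the coefficient of the main term by comparing with a limit which is known without a rate. Let $k_0\in K$ satisfy $k_0a_sk_0^{-1}=a_{-s}$. Then $(xk_0)^+=x^-$ and $\phi(xk_0a_s)=\phi(xa_{-s})$.

\begin{proof}[Proof of Theorem \ref{haar}]
We may assume that Theorem \ref{asym} also applies with $q=2$. Using it with $\mathbf g=(k_0,1)$, together with Lemma \ref{phi}(4), we get for $\Psi\in C_c^\infty(X)$
$$W_0(k_0,1)\,I(\Psi)=\lim_{s\to\infty}e^{2\theta s}\int\phi(xa_{-2s})\Psi(x)\,dx=c_2\,\mbr(\Psi).$$
Hence $W_0(k_0,1)>0$, and
\begin{equation}\label{id}
I=c_3\,\mbr\quad\text{on }C_c^\infty(X),\qquad\text{with }c_3>0 .
\end{equation}
The theorem is now Theorem \ref{asym}, with $W=c_3^q\,W_0$.
\end{proof}

\subsection{Proof of Theorem \ref{mult}}\label{ss:br}
Let $q=r+2$ and $t=e^s$, and take $\mathbf g=(k_0,n_{v_0},\dots,n_{v_r})\in G^{(q)}$. Put $\Theta(x)=\prod_i\Psi_i(xn_{v_i}a_s)$. By \eqref{brs},
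$$\int_X\prod_{i=0}^r\Psi_i(xn_{tv_i})\,d\mbr(x)=e^{\theta s}\,\mbr(\Theta).$$
For $s_1\ge s$, consider
$$U(s_1):=e^{\theta s_1}\int\phi(xk_0a_{s_1})\,\Theta(x)\,dx .$$
We have $U(s)=e^{\theta s}\cM_s(\phi,\Psi_0,\dots,\Psi_r)$, and $U(s_1)\to c_2\,\mbr(\Theta)$ as $s_1\to\infty$ by Lemma \ref{phi}(4). Moreover $U'(s_1)=e^{\theta s_1}\cM(\phi',\Psi_0,\dots,\Psi_r)$, with times $(s_1,s,\dots,s)$. By Lemma \ref{phi}(3) and Corollary \ref{fast}, this is $O(e^{(\theta-\sigma)s_1})$, uniformly in $s$. Integrating over $s_1\ge s$, we obtain
$$c_2\,t^{r\theta}\int_X\prod_{i=0}^r\Psi_i(xn_{tv_i})\,d\mbr(x)=e^{q\theta s}\cM_s(\phi,\Psi_0,\dots,\Psi_r)+O(e^{(q\theta-\sigma)s}).$$
Theorem \ref{asym} and \eqref{id} now give all the assertions, with $W(v)=c_2^{-1}c_3^{r+1}W_0(\mathbf g)$. \qed

\subsection{Configurations in the limit set}
In this subsection $\G$ is convex cocompact, with no condition on $\delta$.

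\begin{lem}\label{conf}
Let $v$ be a configuration and let $\Psi_i\in C_c(X)$. Suppose that $\int\prod_i\Psi_i(xn_{tv_i})\,d\mbr\ne0$ for arbitrarily large $t$. Then there is $y\in G$ such that $y^-$ and all the points $(yn_{v_i})^+$ belong to $\Lambda$.
\end{lem}

\begin{proof}
For each such $t$ there is $x_t\in G$ with $x_t^-\in\Lambda$ and $\G x_tn_{tv_i}\in\supp\Psi_i$ for all $i$. Put $y_t=x_ta_{-\log t}$. The points $y_tn_{v_i}a_{\log t}\,o$ are within bounded distance of $\G o$, and the segment joining the first two passes within bounded distance of $y_to$. So $y_to$ is within bounded distance of the convex hull of $\Lambda$. After translating by $\G$ and passing to a subsequence, $y_t$ converges to some $y$. Then $y^-\in\Lambda$, and $(yn_{v_i})^+=\lim y_tn_{v_i}a_{\log t}\,o\in\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pattern}]
We may assume that $\delta<d$, since otherwise $\Lambda$ is the whole sphere, and that $F=\{\infty,v_0,\dots,v_r\}$ with $r\ge1$. If $\theta$ is small enough, then $W(v)>0$ in Theorem \ref{mult}, and Lemma \ref{conf} applies.
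\end{proof}

\begin{proof}[Proof of Theorem \ref{fail}]
Suppose that no configuration has the stated property. Apply Lemma \ref{conf} to the configuration formed by the points of $j^{-1}\mathbb Z^d$ of norm at most $j$, and let $y_j$ be the resulting element. As $y_j^\pm\in\Lambda$ and $\G$ is convex cocompact, we may assume that $y_j\to y$. Since $\Lambda$ is closed, $(yn_v)^+\in\Lambda$ for every $v\in\br^d$. So $\Lambda$ is the whole sphere and $\G$ is a cocompact lattice, contrary to the hypothesis.
\end{proof}

\end{document}
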